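\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rr}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\GG}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\p}{\partial}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\MK}{{\rm M}}
\newcommand{\MI}{{\rm M}_{\rm I}}
\newcommand{\MU}{{\rm M}_{{\rm I}\cup{\rm II}}}
\newcommand{\sH}{\mathscr H}
\newcommand{\cH}{\mathcal H}
\newcommand{\HI}{\mathcal H_{\rm I}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
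\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sA}{\mathsf A}
\newcommand{\coinf}{C^\infty_{\rm c}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The Unruh state on Kerr--Newman spacetimes]{The Unruh state for massive charged fermions on subextremal and extremal Kerr--Newman spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Unruh state for Dirac fields of arbitrary mass and charge is pure and Hadamard on every Kerr--Newman black hole with $a^2+Q^2\le M^2$, up to the Cauchy horizon. In the subextremal case we show that on the Kruskal extension the Hadamard condition fails exactly on one of the two long horizons. We also show that the Unruh state is the only invariant Hadamard state without incoming particles, and that for $a\neq0$ no invariant state is Hadamard on the whole Kruskal extension. The main ingredient is an exponential tunnelling estimate at superradiant frequencies, which replaces both conformal traces at null infinity and asymptotic completeness.
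\end{abstract}

\maketitle

\section{Introduction and summary}

\subsection{Introduction}
A quantum field outside a collapsing star is expected to approach a stationary state in which nothing arrives from infinity, while the horizon radiates at the Hawking temperature. This is the \emph{Unruh state} \cite{Un}. To be physically admissible it has to satisfy the \emph{Hadamard condition}, on which the renormalization of the stress-energy tensor rests.

For the massless scalar field on Schwarzschild spacetime, the Hadamard condition was established by Dappiaggi--Moretti--Pinamonti \cite{DMP}. G\'erard--H\"afner--Wrochna \cite{GHW} obtained the first result for rotating black holes, namely for massless Dirac fields on Kerr spacetime with $|a|\ll M$. H\"afner--Klein \cite{HK1} extended it to all $|a|<M$. These works leave three questions open.
\begin{enumerate}
\item Both proofs for Kerr spacetime control singularities through the conformal trace of a solution on past null infinity. A massive field has no such trace. The massive, possibly charged, case is pointed out as open in \cite[Subsect.~1.4]{GHW} and \cite[Sect.~1]{HK1}.
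\item Extremal black holes are not covered, see \cite[Sect.~1]{HK1}.
\item The state is defined on the whole Kruskal extension, and it is expected in \cite[Remark 8.4]{GHW} to fail the Hadamard condition precisely on the long horizon $\sH_L$.
\end{enumerate}
We settle these three questions.

\subsection{Main results}
Consider a Kerr--Newman black hole with parameters $M>0$, $a^2+Q^2\le M^2$, and a Dirac field of mass $m\ge0$ and charge $q\in\rr$. Let $\kappa$, $\Omega$, $\Phi$ be the surface gravity, angular velocity and electric potential of the event horizon, and let $v_{\sH}=\p_t+\Omega\p_\varphi$. We write $\MI$ for the exterior region. If $\kappa>0$, then $\MU$ is the union of $\MI$, the future event horizon and the interior up to the Cauchy horizon, and $\MK\supset\MU$ is the Kruskal extension. If $\kappa=0$, the event horizon is itself the Cauchy horizon, and we set $\MU=\MI$.

On the space of square-integrable solutions in $\MI$, let $H$ and $L$ be the generators of time translations and rotations, and let $K=H+\Omega L+q\Phi$. Let $P$ be the orthogonal projection on the solutions that emerge from the past horizon $\sH_-$. In $\MI$ the Unruh state has the covariances
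\begin{equation}\label{e.CI}
C^\pm_{\rm I}=\chi^\pm(K)P+\one_{\rr^\pm}(H)(\one-P),\qquad
\chi^\pm(s)=\begin{cases}(1+\ee^{\mp2\pi s/\kappa})^{-1}&\text{if }\kappa>0,\\ \one_{\rr^\pm}(s)&\text{if }\kappa=0,\end{cases}
\end{equation}
where $\rr^+=(0,\infty)$ and $\rr^-=(-\infty,0]$. The states $\omega_{\MU}$ and $\omega_{\MK}$ on the larger regions are given in Definition \ref{d.unruh}.

\begin{theorem}\label{t.main}
Let $a^2+Q^2\le M^2$, $m\ge0$ and $q\in\rr$. Then:
\begin{enumerate}
\item the Unruh state $\omega_{\MU}$ is pure, stationary and axisymmetric;
\item its restriction to $\MI$ has the covariances \eqref{e.CI}, so on $\sH_-$ it is thermal with respect to $K$ at the Hawking temperature $\kappa/2\pi$;
\item $\omega_{\MU}$ is a Hadamard state.
\end{enumerate}
\end{theorem}

The second theorem shows that this cannot be improved on the Kruskal extension, either for the Unruh state or, when $a\ne0$, by changing the state. We call a state \emph{invariant} if it is invariant under the flow of $v_{\sH}$.

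\begin{theorem}\label{t.sharp}
Let $a^2+Q^2<M^2$, $m\ge0$ and $q\in\rr$. Then:
\begin{enumerate}
\item the pure state $\omega_{\MK}$ is Hadamard on an open set $\cU\subset\MK$ if and only if $\cU\cap\sH_L=\emptyset$;
\item $\omega_{\MU}$ is the only invariant Hadamard state on $\MU$ without incoming particles, meaning that the compressions of its covariances to $\Ran(\one-P)$ are $\one_{\rr^\pm}(H)$;
\item if $a\neq0$, there is no invariant Hadamard state on $\MK$.
\end{enumerate}
\end{theorem}

For $m=Q=0$ and $|a|<M$, Theorem \ref{t.main} is the result of \cite{GHW,HK1}. In the extremal case we make no claim about extensions of the state across the horizon.

Let us describe the proof of the Hadamard property. By a criterion from \cite{GHW}, one has to show that the two terms of $(C_{\rm I}^-)^{1/2}\phi$ are regular at future-pointing null covectors $\xi$, for every $L^2$ solution $\phi$. The spectral cutoffs in \eqref{e.CI} take care of this whenever the corresponding Killing energy is positive. If $\xi\cdot\p_t\le0$, the null geodesic comes out of $\sH_-$, where $(\one-P)\phi$ has no data. The real problem is the first term at \emph{superradiant} covectors, $\xi\cdot v_{\sH}\le0<\xi\cdot\p_t$. Their geodesics come from infinity, and this is where masslessness was used before.

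We argue instead that a wave emerging from $\sH_-$ can reach these covectors only by tunnelling. After separation of variables, the radial equation is a one-dimensional Dirac equation with a potential $f$. At superradiant frequency $\sigma$ this potential crosses the spectral gap and satisfies
\[
\p_rf\ge\sigma,
\]
even at extremality. Once $\sigma$ is large compared with $m$, this gives a positive commutator estimate on the whole line. It follows that the flux through the gap is exponentially small. For a solution in $\Ran P$, that flux controls everything beyond the gap. The resulting bound is Theorem \ref{t.tunnel}. No analysis of the trapped set is needed.

\subsection{Physical interpretation}
For $\kappa>0$, the scattering theory of H\"afner--Nicolas \cite{HN} and Daud\'e \cite{Da} identifies $\Ran(\one-P)$ with the solutions that come from infinity, and $H$ on this subspace with the free Hamiltonian. Thus \eqref{e.CI} is the Minkowski vacuum for incoming particles. It is the state considered in \cite{GHW} when $m=Q=0$, and it is the final state in H\"afner's model of collapse \cite{Ha}. We mention this only for comparison, since our proofs do not use these results. For $\kappa=0$, \eqref{e.CI} is the zero-temperature version of the same prescription.

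\subsection{Bibliographical remarks and related settings}
For bosons, the Hadamard property of the Unruh state on rotating black holes was studied by Klein \cite{Kl} on Kerr--de Sitter spacetime, and by H\"afner--Klein \cite{HK2} for Teukolsky fields on subextremal Kerr spacetime. The breakdown on the past horizon is stated as an expectation in \cite{HK2} as well.

We take from \cite{GHW} the Hilbert space framework, the form \eqref{e.CI} of the covariances and the criterion in Lemma \ref{l.crit}. Lemma \ref{l.spec} is a variant of \cite[Lemma 8.6]{GHW}, and the idea goes back to Sahlmann--Verch \cite{SV}. The use of the sign of the Killing energies along a geodesic, rather than the causal character of the Killing fields, follows \cite{HK1}. The monotonicity of $f$ is a form of the principle that superradiant frequencies are not trapped. Together with frequency-dependent currents, this principle is central to the work of Dafermos--Rodnianski--Shlapentokh-Rothman \cite{DRS} on the wave equation.

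Theorem \ref{t.sharp} rests on the scaling idea of Kay--Wald \cite{KW} and Fredenhagen--Haag \cite{FH}. Part (3) is a fermionic counterpart of the Kay--Wald non-existence theorem. Their argument uses superradiant amplification, which is absent for Dirac fields, and we conclude instead in the spirit of Pinamonti--Sanders--Verch \cite{PSV}. This agrees with the computations of Casals et al.\ \cite{CDNOW}. For the massless scalar field on Schwarzschild spacetime, a statement like (2) was recently derived at a physical level of rigor by Gralla--Mizuno--Salamat \cite{GMS}.

\subsection{Structure of the paper}
Sections \ref{s.gen} and \ref{s.KN} contain the setup. Traces on the horizons are constructed in Section \ref{s.traces}, and the tunnelling estimate is proved in Section \ref{s.tunnel}. Theorem \ref{t.main} is proved in Section \ref{s.unruh} and Theorem \ref{t.sharp} in Section \ref{s.inv}. Elementary geometric facts are collected in Appendix \ref{s.app}.

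\section{Dirac fields and Hadamard states}\label{s.gen}

\subsection{$L^2$ solutions}
We use the spinor conventions of \cite[Sect.~2]{GHW}, with Clifford multiplication $\gamma$ and Hermitian form $\beta$, and we write $D=\ii^{-1}\p$. On a globally hyperbolic four-dimensional spacetime with a real potential $A$, let
\[
\slashed D=g^{\mu\nu}\gamma(e_\mu)\big(\nabla_{e_\nu}-\ii qA(e_\nu)\big)+m .
\]
The Hilbert space $\cH$ of \emph{$L^2$ solutions} is the completion of the smooth space-compact solutions of $\slashed D\phi=0$. The squared norm is the flux of the Dirac current through a Cauchy surface. The space $\cH$ embeds continuously in $L^2_{\rm loc}$. Up to a constant of modulus one, the adjoint of this embedding for the pairing $\int\bar w\cdot\beta\phi$ is the causal propagator $\GG:L^2_{\rm c}\to\cH$.

Let $\cN=\cN^+\cup\cN^-$ be the set of non-zero null covectors, where $\xi\in\cN^\pm$ if $\pm\xi\cdot v>0$ for all future directed time-like $v$. The operator $(\slashed D-2m)\slashed D$ has scalar principal symbol $-g^{-1}(\xi,\xi)$. Hence $\WF(\phi)\setminus\WF(\slashed D\phi)$ lies in $\cN$ and propagates along null bicharacteristics.

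\subsection{The Hadamard condition}
A state $\omega$ on the CAR algebra has \emph{covariances} $C^\pm\in B(\cH)$, defined by
\[
\omega(\psi(\phi_1)\psi^*(\phi_2))=(\phi_1|C^+\phi_2),\qquad \omega(\psi^*(\phi_2)\psi(\phi_1))=(\phi_1|C^-\phi_2).
\]
They satisfy $C^\pm\ge0$ and $C^++C^-=\one$. Every such pair defines a quasi-free state, which is pure if and only if $C^\pm$ are projections, see \cite[App.~B]{GHW}. If $C^\pm$ are projections, this Fock state is the only state with these covariances, because its vector is annihilated by all annihilation operators.

Let $\Lambda^\pm$ be the kernel of $(w_1,w_2)\mapsto(\GG w_1|C^\pm\GG w_2)$. The state is \emph{Hadamard on} an open set $\cU$ if $\WF(\Lambda^\pm)'\subset\cN^\pm\times\cN^\pm$ over $\cU\times\cU$. The next lemma is \cite[Thm.~4.3]{GHW} together with its converse.

\begin{lemma}\label{l.crit}
A state is Hadamard on $\cU$ if and only if $\WF((C^\pm)^{1/2}\phi)\subset\cN^\pm$ over $\cU$ for all $\phi\in\cH$.
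\end{lemma}

\begin{proof}
Regard $T=(C^+)^{1/2}$ as a map $\cH\to L^2_{\rm loc}$, so that $\Lambda^+=TT^*$. Let $\sA$ be a compactly supported pseudo-differential operator in $\cU$ whose microsupport avoids $\cN^+$. If the state is Hadamard, then $\sA TT^*\sA^*$ is smoothing, so $\sA T$ maps $\cH$ into every Sobolev space.

Conversely, suppose that $\sA T\cH\subset C^\infty$ for all such $\sA$. By the closed graph theorem, $\sA\Lambda^+:L^2_{\rm c}\to C^\infty$ is continuous. So the first covector of a point of $\WF(\Lambda^+)'$ is either zero or in $\cN^+$, and by symmetry so is the second. The analogous statement holds for $\Lambda^-$. A point with one zero covector can then belong to only one of the two wavefront sets. It would therefore belong to $\WF(\Lambda^++\Lambda^-)'=\WF(\GG)'$, which has no such points.
\end{proof}

\subsection{Spectral cutoffs}
Let $v$ be a complete Killing field preserving $A$. Let $H_v$ be the self-adjoint generator of its action on $\cH$, possibly shifted by a real constant. It acts on solutions as a first order operator with principal symbol $\xi\cdot v$.

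\begin{lemma}\label{l.spec}
Let $F$ be a bounded Borel function with $F(s)=O(|s|^{-\infty})$ as $s\to\pm\infty$, for one choice of sign. Then $\WF(F(H_v)\phi)\subset\{\pm\xi\cdot v\le0\}$ for all $\phi\in\cH$.
\end{lemma}

\begin{proof}
Take the upper sign and a covector with $\xi\cdot v>0$. Choose local coordinates $z$ with $v=\p_{z^1}$. We test against $w=w_0(z)\ee^{\ii z\cdot\eta}$, where $w_0\in\coinf$ and $\eta$ lies in a small cone around $\xi$, so that $\eta_1\ge c|\eta|$. The part of $F(H_v)\phi$ with $H_v>\eta_1/2$ has norm $O(\eta_1^{-\infty})$. The other part equals $(H_v-\eta_1)^N\phi_N$ with $\|\phi_N\|=O(\eta_1^{-N})$. The formal adjoint of $(H_v-\eta_1)^N$ applied to $w$ is bounded uniformly in $\eta$. So the pairing with $w$ is $O(|\eta|^{-N})$ for all $N$.
\end{proof}

\section{The Dirac equation on Kerr--Newman spacetime}\label{s.KN}

\subsection{The exterior region}
Set
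\[
\Delta=r^2-2Mr+a^2+Q^2=(r-r_+)(r-r_-),\qquad r_\pm=M\pm d,\qquad \rho^2=r^2+a^2\cos^2\theta,
\]
where $d=(M^2-a^2-Q^2)^{1/2}$. On $\MI=\rr_t\times(r_+,\infty)_r\times\bS^2$ we have
\[
g=-\frac{\Delta}{\rho^2}(dt-a\sin^2\theta\,d\varphi)^2+\frac{\sin^2\theta}{\rho^2}\big((r^2+a^2)d\varphi-a\,dt\big)^2+\frac{\rho^2}{\Delta}dr^2+\rho^2d\theta^2
\]
and $A=-Qr\rho^{-2}(dt-a\sin^2\theta\,d\varphi)$. The horizon constants are
\[
\kappa=\frac{d}{r_+^2+a^2},\qquad \Omega=\frac{a}{r_+^2+a^2},\qquad \Phi=\frac{Qr_+}{r_+^2+a^2}.
\]
We use two radial variables $x\in\rr$ and $y$, defined by
\[
dx=\frac{r^2+a^2}{\Delta}\,dr,\qquad dy=\frac{dr}{\sqrt\Delta}=b\,dx,\qquad b=\frac{\sqrt\Delta}{r^2+a^2}.
\]
For fixed $r$, the Killing field $v_r=(r^2+a^2)\p_t+a\p_\varphi$ is time-like and future directed at the points of radius $r$, and $v_{r_+}=(r_+^2+a^2)v_{\sH}$. We set
\[
p_\xi(r)=\xi\cdot v_r=(r^2+a^2)\xi_t+a\xi_\varphi .
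\]
A null covector at radius $r$ belongs to $\cN^+$ if and only if $p_\xi(r)>0$.

\subsection{Extensions}
In the coordinates $u=t-x$, $r$, $\theta$, $\varphi-\int a\Delta^{-1}dr$, the metric and the gauge-transformed potential $A+Qr\Delta^{-1}dr$ extend smoothly across the \emph{past horizon} $\sH_-=\{r=r_+\}$. This holds for all $\kappa\ge0$. The future horizon $\sH_+$ is attached in the same way, using $t+x$.

If $\kappa>0$, the coordinates $U=\ee^{-\kappa(t-x)}$, $V=\ee^{\kappa(t+x)}$, $\theta$, $\varphi-\Omega t$ give the \emph{Kruskal extension} $\MK$, on which $r>r_-$ and the potential $A+\Phi\,dt$ is smooth \cite{Ca}. As in \cite{GHW}, we set
\begin{gather*}
\MI=\{U,V>0\},\qquad \MK_{\rm I'}=\{U,V<0\},\qquad \MU=\{V>0\},\\
\sH_L=\{V=0\}\supset\sH_-,\qquad \sH_R=\{U=0\}\supset\sH_+ .
\end{gather*}
The two \emph{long horizons} $\sH_L$ and $\sH_R$ meet at the crossing sphere $S(r_+)$. Their future directed generators are $-\p_U$ and $\p_V$, and $v_{\sH}=\kappa(V\p_V-U\p_U)$. The \emph{wedge reflection} $(U,V)\mapsto(-U,-V)$ preserves the metric and the potential and reverses the time orientation.

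The next two lemmas are proved in Appendix \ref{s.app}.

\begin{lemma}\label{l.gh}
The sets $\{t={\rm const}\}$ are Cauchy surfaces of $\MI$. If $\kappa>0$, then $\{U=V\}$ is a Cauchy surface of $\MK$, and $\MU$ is causally convex. A null geodesic of $\MK$ that meets $\MU$ either meets $\MI$ or crosses $\sH_L$ transversally.
\end{lemma}

\begin{lemma}\label{l.geo}
A bicharacteristic in $\cN^+$ over $\MI$ with $\xi_t\le0$ crosses $\sH_-$ transversally in the past.
\end{lemma}

\subsection{Separated form}
We use the form of the equation due to Chandrasekhar and Page \cite{Ch,Pa}, see \cite[Sect.~2]{FKSY}. Multiply the components of $\phi$ in Carter's frame by $\Delta^{1/4}(r\mp\ii a\cos\theta)^{1/2}$, with the sign given by the chirality. The result is a function $\Psi(t,x)$ with values in the space $\fh$ of $L^2$ sections of a rank $4$ Hermitian bundle over $\bS^2$. The Dirac equation becomes
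\begin{equation}\label{e.dirac}
\big(D_t+\nu(x)+\Gamma^1D_x+b(x)B(D_t,r)\big)\Psi=0,
\end{equation}
where, with $e=qQ$,
\begin{gather*}
\nu=\frac{aD_\varphi+er}{r^2+a^2},\qquad B(\sigma,r)=\cA(\sigma)+mr\Gamma^0,\\
\cA(\sigma)=\slashed D_{\bS^2}+a\sigma\sin\theta\,\Gamma^3+am\cos\theta\,\Gamma^5 .
\end{gather*}
Here $\Gamma^0,\Gamma^1,\Gamma^2,\Gamma^3,\Gamma^5$ are anticommuting Hermitian involutions, and
\[
\slashed D_{\bS^2}=\Gamma^2\big(D_\theta+\tfrac1{2\ii}\cot\theta\big)+\Gamma^3(\sin\theta)^{-1}D_\varphi
\]
consists of two copies of the Dirac operator of the round sphere.

The operator $\cA(\sigma)$ is self-adjoint on $\fh$. It commutes with $D_\varphi$ and anticommutes with $\Gamma^0$ and $\Gamma^1$. In particular $B$ anticommutes with $\Gamma^1$, and $B^2=\cA^2+m^2r^2$. Since $|\slashed D_{\bS^2}|\ge|k|$ on $\Ker(D_\varphi-k)$, $k\in\mathbb Z+\frac12$, we have
\begin{equation}\label{e.ang}
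|\cA(\sigma)|\ge|k|-|a|(|\sigma|+m)\quad\text{on }\Ker(D_\varphi-k).
\end{equation}

We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the scalar product and norm of $\fh$. The coefficient of $D_t$ in \eqref{e.dirac} is $\cJ=1+ab\sin\theta\,\Gamma^3$, and $\frac12\le\cJ\le\frac32$. The space $\HI$ of $L^2$ solutions on $\MI$ has the norm $\|\phi\|^2=\int\langle\Psi,\cJ\Psi\rangle dx$. Conservation of the current gives
\begin{equation}\label{e.cons}
\frac{d}{dt}\int\vartheta\,\langle\Psi,\cJ\Psi\rangle\,dx=\int\vartheta'\,\langle\Psi,\Gamma^1\Psi\rangle\,dx
\end{equation}
for all $\phi\in\HI$ and all smooth $\vartheta(x)$ with $\vartheta'\in\coinf(\rr)$.

The operators $H=D_t$ and $L=D_\varphi$ are self-adjoint on $\HI$ and commute. In the gauge that is smooth on $\MK$, the flow of $v_{\sH}$ is generated by $K=H+\Omega L+q\Phi$.

\section{Traces on the horizons}\label{s.traces}

\subsection{The past horizon}
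Let $\fh_\pm=\Ker(\Gamma^1\mp1)$ and $Z(x)=\exp(-\ii\int_0^x\nu)$. Put
\[
F(u,x)=Z(x)^{-1}\Psi(u+x,x)=F_++F_-,\qquad F_\pm\in\fh_\pm .
\]
This is the change of coordinates and gauge adapted to $\sH_-$. Equation \eqref{e.dirac} becomes
\begin{equation}\label{e.star}
D_xF_++bBF_-=0,\qquad (2D_u+2\nu-D_x)F_-+bBF_+=0,
\end{equation}
with $B=B(D_u,r)$. In a spin frame that is regular at $\sH_-$, the components of $\phi$ are $F_+$ and $\Delta^{-1/2}F_-$, up to smooth invertible factors. On $\sH_-$, the spinor $\gamma(dr)\phi$ and the flux depend only on $F_+$. The flux is the squared norm of $F_+$ in $L^2(\sH_-):=L^2(\rr_u;\fh_+)$.

\begin{lemma}\label{l.smooth}
Smooth space-compact solutions on $\MI$ extend smoothly up to $\sH_-$, and $\HI$ embeds continuously in $L^2_{\rm loc}(\MI\cup\sH_-)$.
\end{lemma}

This standard fact is proved in Appendix \ref{s.app}.

\begin{proposition}\label{p.wave}
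There is an isometry $W_-:L^2(\sH_-)\to\HI$ such that
\begin{equation}\label{e.wave}
\lim_{t\to-\infty}\int\big|(W_-h)(t,x)-Z(x)h(t-x)\big|^2dx=0 .
\end{equation}
It satisfies $HW_-=W_-D_u$ and $LW_-=W_-D_\varphi$. On smooth space-compact solutions, its adjoint $S_-=W_-^*$ is the trace $\phi\mapsto F_+|_{\sH_-}$.
\end{proposition}

\begin{proof}
We use Cook's method, with a correction term that is needed when $\kappa=0$. The operator $K_0=D_u+\nu(-\infty)$ is injective and is essentially self-adjoint on smooth compactly supported sections. So the vectors $h=K_0h_1$, with $h_1$ smooth and compactly supported, are dense. For such $h$, insert $F_+=h$ and $F_-=-\frac12bBh_1$ in \eqref{e.star}. The two errors are
\[
-\tfrac12b^2B^2h_1,\qquad -\big(\nu-\nu(-\infty)\big)bBh_1+\tfrac12D_x(bB)h_1 .
\]
As $x\to-\infty$, both $b$ and $r-r_+$ are $O(|x|^{-1})$ and $\p_xb=O(x^{-2})$. So the errors are $O(x^{-2})$. At time $t$ they are supported in $x=t+O(1)$, hence their norms are integrable near $t=-\infty$. Duhamel's formula gives a unique solution $W_-h$ satisfying \eqref{e.wave}. Since $\cJ\to1$ as $x\to-\infty$, we have $\|W_-h\|=\|h\|$.

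Property \eqref{e.wave} extends to all $h$ by density, and it implies the intertwining relations. It also gives, for all $\phi\in\HI$,
\begin{equation}\label{e.weak}
(h|S_-\phi)=\lim_{t\to-\infty}\int\langle h(u),F_+(u,t-u)\rangle\,du .
\end{equation}
The last assertion follows from this and Lemma \ref{l.smooth}.
\end{proof}

We set $P=W_-W_-^*$. This is an orthogonal projection commuting with $H$ and $L$, and $\Ker P=\Ker S_-$. Neither $H$ nor $K$ has eigenvectors in $\Ran P$. By \eqref{e.wave}, every $\phi\in\Ran P$ satisfies
\begin{equation}\label{e.noin}
\lim_{t\to-\infty}\int_{x>x_1}|\Psi(t,x)|^2dx=0\quad\text{for all }x_1\in\rr .
\end{equation}
The same construction for $t\to+\infty$, with the profiles $Z(x)^{-1}h(t+x)$ in $\fh_-$, gives an isometry $W_+:L^2(\sH_+)\to\HI$ and the trace $S_+=W_+^*$. Elements of $\Ran W_+$ satisfy \eqref{e.noin} with $t\to+\infty$.

\subsection{The long horizons}
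Let $\kappa>0$. Restricting Cauchy data on $\{U=V\}$ gives $\cH_{\MK}=\HI\oplus\cH_{\rm I'}$. The wedge reflection lifts to spinors. It defines a unitary operator $R$ on $\cH_{\MK}$, with scalar square, which exchanges the two summands. On wavefront sets it exchanges $\cN^+$ and $\cN^-$.

The flux of a spinor through $\sH_L$ depends only on its class modulo $\Ker\gamma(dV)$. Let $L^2(\sH_L)$ be the space of classes with finite flux. Along the generators, $\Ker\gamma(dV)$ is parallel, $U$ is an affine parameter and the area element is constant. Parallel transport therefore identifies $L^2(\sH_L)$ with a space of $L^2$ functions of $U\in\rr$ with values in sections over $S(r_+)$. This defines $D_U$.

The flow of $v_{\sH}$ commutes with parallel transport. Over $S(r_+)$ it is a boost, which multiplies classes by a positive number. So it acts on $L^2(\sH_L)$ by the unitary dilations in $U$. The reflection $R$ acts as $U\mapsto-U$ composed with a unitary independent of $U$. We define $L^2(\sH_R)$ and $D_V$ in the same way. The maps
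\[
S_L=S_-\oplus RS_-R^{-1}:\cH_{\MK}\to L^2(\sH_L),\qquad S_R=S_+\oplus RS_+R^{-1}:\cH_{\MK}\to L^2(\sH_R)
\]
have isometric adjoints. They are the traces on the dense subspace of smooth solutions whose Cauchy data are compactly supported away from $S(r_+)$.

Let $\imath_\mp$ be the inclusions of $L^2(\sH_-)$ in $L^2(\sH_L)$ and of $L^2(\sH_+)$ in $L^2(\sH_R)$. By \cite[Lemma D.1]{GHW}, the compression of $\one_{\rr^\pm}(D_s)$ to $L^2(\rr^+_s)$ is $(1+\ee^{\mp\pi(sD_s+D_ss)})^{-1}$. Hence
\begin{equation}\label{e.thermal}
\begin{aligned}
W_-\,\imath_-^*\one_{\rr^\pm}(-D_U)\imath_-&=\chi^\pm(K)W_-,\\
W_+\,\imath_+^*\one_{\rr^\pm}(D_V)\imath_+&=\chi^\pm(K)W_+ .
\end{aligned}
\end{equation}

\subsection{Wavefront sets from traces}
Let $(s,S)$ be one of the pairs $(r-r_+,S_-)$, $(V,S_L)$, $(U,S_R)$. For an $L^2$ solution $\phi$ we have, across the corresponding horizon $\{s=0\}$,
\begin{equation}\label{e.jump}
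\slashed D(\one_{\{s>0\}}\phi)=\delta(s)\,\gamma(ds)S\phi .
\end{equation}
Indeed, this holds on a dense set of smooth solutions, and both sides are continuous in $\phi$.

\begin{lemma}\label{l.trace}
Suppose that a null bicharacteristic crosses $\{s=0\}$ transversally at a covector whose pullback to $\{s=0\}$ is not in $\WF(S\phi)$. Then its part in $\{s>0\}$ does not meet $\WF(\phi)$.
\end{lemma}

\begin{proof}
The horizon is null, so by transversality the covector is not conormal to it. The right-hand side of \eqref{e.jump} is therefore regular along the bicharacteristic. Since $\one_{\{s>0\}}\phi$ vanishes for $s<0$, the claim follows by propagation of singularities.
\end{proof}

\section{Tunnelling at superradiant frequencies}\label{s.tunnel}

\subsection{Statement}
For a pair $(\sigma,k)$ of spectral parameters of $(H,L)$, set
\[
p(r)=(r^2+a^2)\sigma+ak+er,\qquad f(r)=\frac{p(r)}{\sqrt{\Delta}} .
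\]
Thus $(r_+^2+a^2)^{-1}p(r_+)$ is the corresponding value of $K$.

\begin{theorem}\label{t.tunnel}
Let $r_+<r_*<r'<r''$. There are $\sigma_0,c,C>0$ and $\epsilon\ge0$, with $\epsilon>0$ if $\kappa>0$ and $\epsilon=0$ if $\kappa=0$, such that the following holds. Let
\[
\Theta^\pm=\{(\sigma,k):\ \pm\sigma>\sigma_0,\ \ \pm p(r_+)<\epsilon^3|\sigma|,\ \ \pm p(r_*)>0\}.
\]
Then for all $\phi\in\Ran P$ and $n\in\mathbb N$,
\[
\big\|\one_{[n,n+1)}(|H|)\,\one_{\Theta^\pm}(H,L)\phi\big\|_{L^2(\rr_t\times[r',r'']\times\bS^2)}\le C\ee^{-cn}\|\phi\| .
\]
\end{theorem}

We treat $\Theta^+$. For $\Theta^-$ one multiplies the radial equation \eqref{e.ode} below by $-1$. This changes the signs of $p$, $\cA$, $\Gamma^0$, $\Gamma^1$ and affects none of the arguments.

\subsection{Frequency localization}\label{ss.loc}
Let $\zeta,\chi\in\coinf(\rr)$ with $\chi$ even, and let $\lambda\ge1$. Consider the Fourier multiplier
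\[
\Pi=\zeta(D_t)\chi(\cA(D_t)/\lambda).
\]
Since $\|\p_\sigma\cA\|\le|a|$, Duhamel's formula for $\ee^{\ii s\cA(\sigma)}$ gives $\|\p_\sigma^j\chi(\cA(\sigma)/\lambda)\|\le C_j\lambda^{-j}$. So $\Pi$ is a convolution in $t$ with a $B(\fh)$-valued kernel of norm $O((1+|t|)^{-2})$, uniformly in $\lambda$ and under translations of $\zeta$.

As $\chi$ is even, $\Pi$ commutes with $\Gamma^0$ and $\Gamma^1$, and therefore with the operator in \eqref{e.dirac}. It follows that $\Pi$ is uniformly bounded on $\HI$ and commutes with $H$ and $L$. By dominated convergence, $\Pi$ preserves \eqref{e.noin} and its analogue for $t\to+\infty$, and \eqref{e.weak} shows that $S_\pm\Pi=\Pi S_\pm$. If $\chi=1$ near $0$, then $\Pi\to\zeta(H)$ strongly as $\lambda\to\infty$.

We say that $\phi\in\HI$ is \emph{localized} by $\Pi$ if $0\le\zeta,\chi\le1$, $\Pi\phi=\phi$ and $L\phi=k\phi$ for some $k$. Let $\fh_\sigma\subset\Ker(D_\varphi-k)$ be the finite-dimensional spectral subspace of $\cA(\sigma)/\lambda$ associated with $\supp\chi$. The Fourier transform of \eqref{e.dirac} in $t$, with a source added, is the \emph{radial equation}
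\begin{equation}\label{e.ode}
\Gamma^1D_xX+b(f+B)X=Y,\qquad X(x),Y(x)\in\fh_\sigma .
\end{equation}
Let $\mu_0(x)$ be a real, locally Lipschitz function and $\cM=\mu_0(f+B)$. Since $\p_xX=-\ii b\Gamma^1(f+B)X+\ii\Gamma^1Y$, we obtain
\begin{align}
\p_x\langle X,\cM X\rangle&=\langle X,(\p_x\cM)X\rangle+2\operatorname{Re}\langle\cM X,\ii\Gamma^1Y\rangle,\label{e.mult}\\
\p_x|X|^2&=-2b\langle X,\ii\Gamma^1BX\rangle+2\operatorname{Re}\langle X,\ii\Gamma^1Y\rangle.\label{e.norm}
\end{align}
If $Y=0$, then the flux $\langle X,\Gamma^1X\rangle$ is constant, and a second differentiation gives
\begin{equation}\label{e.convex}
\p_y^2|X|^2=4\langle X,(B^2+fB)X\rangle-2m\sqrt\Delta\,\langle X,\ii\Gamma^1\Gamma^0X\rangle .
\end{equation}

A priori, solutions are not square-integrable in time, so we introduce a cutoff. Fix $\eta\in\coinf(\rr)$ equal to $1$ near $0$, and let $\eta_T(t)=\eta(t/T)$. For $\phi$ localized by $\Pi$, let $X_T$ and $Y_T$ be the unitary Fourier transforms in $t$ of $\Pi(\eta_T\Psi)$ and $\Pi(-\ii\eta_T'\cJ\Psi)$. They vanish for $\sigma\notin\supp\zeta$. For almost every $\sigma$, $X_T(\sigma)\in H^1(\rr_x;\fh_\sigma)$ solves \eqref{e.ode} with source $Y_T(\sigma)$.

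\begin{lemma}\label{l.time}
With norms taken in $L^2(d\sigma\,dx;\fh)$ and $C$ depending only on $\eta$:
\begin{enumerate}
\item $\|X_T\|\|Y_T\|\le C\|\phi\|^2$, and $\|Y_T\|\to0$ as $T\to\infty$;
\item for every $x_1$,
\[
\limsup_{T\to\infty}\|\one_{\{x>x_1\}}X_T\|\,\|\one_{\{x>x_1\}}Y_T\|\le C\limsup_{|t|\to\infty}\int_{x>x_1}|\Psi(t,x)|^2dx;
\]
\item if $\|\one_I(x)X_T\|$ is bounded for some interval $I$ of positive length, then the Fourier transform $X$ of $\Psi$ belongs to $L^2(d\sigma;H^1_{\rm loc})$, $X_T\to X$ in this space, and $X$ solves \eqref{e.ode} with $Y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from Plancherel's theorem, because $\Pi$ is a contraction of $L^2(dt;\fh)$, $\int\eta_T^2=O(T)$ and $\int(\eta_T')^2=O(T^{-1})$.

In (3), variation of constants in \eqref{e.ode} shows that $\|\one_{I'}X_T\|$ is bounded for every bounded interval $I'$. Since $\Pi(\eta_T\Psi)\to\Psi$ as distributions, we get $\Psi\in L^2(\rr_t\times I';\fh)$. Then $\eta_T\Psi\to\Psi$ in this space, and \eqref{e.ode} gives the convergence of the $x$-derivatives.
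\end{proof}

\subsection{The radial potential}
Constants below may depend on $M,a,Q,m,q$ and $r_*,r',r''$, but never on $\sigma,k,\lambda$. We take $\epsilon$ small, with $\epsilon=0$ if $\kappa=0$, and then $\sigma_0$ large. In particular $\sigma_0\ge\max(4m,|e|/r_+)$.

For $(\sigma,k)\in\Theta^+$ with $p(r_+)\ne0$, we define $r_0\in(r_+,r_*)$ as follows.

\emph{Case 1:} $p(r_+)<0$. Then $r_0$ is the zero of $p$ in $(r_+,r_*)$.

\emph{Case 2:} $0<p(r_+)<\epsilon^3\sigma$, which occurs only if $\kappa>0$. Then $r_0$ is defined by $\Delta(r_0)=\epsilon^2$.

\begin{lemma}\label{l.pot}
There is $\ell>0$, independent of small $\epsilon$, such that the following holds.
\begin{enumerate}
\item $|\cA(\sigma)|\ge r_+\sigma/3$ on $\Ker(D_\varphi-k)$.
\item On $[r_0,\infty)$ we have $0\le f\le\sigma(r+C)$, $\p_rf\ge\sigma/2$ and $r\p_rf-f\ge-C\sigma$. In Case 1, $\p_rf\ge\sigma$ on all of $(r_+,\infty)$.
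\item On the \emph{barrier} $\{0\le y-y(r_0)\le2\ell\}$ we have $r<r'$, $f\le r_+\sigma/36$ and $\p_yf\ge c\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inequality $p(r_+)<\epsilon^3\sigma$ gives $-ak\ge(a^2+r_+^2/2)\sigma$. In particular $\Theta^+$ is empty if $a=0$. Otherwise $|k|-|a|\sigma\ge r_+\sigma/2$, because $|a|\le r_+$. Now apply \eqref{e.ang}.

(2) In Case 1, write $p=\sigma(r-r_0)(r-r_2)$. Here $r_2=-r_0-e/\sigma\in[-2r_*,0]$. We have
\begin{equation}\label{e.fy}
\p_yf=p'-\frac{(r-M)p}{\Delta},\qquad\text{where }\ \frac{r-M}{\Delta}=\frac12\sum_\pm\frac1{r-r_\pm}.
\end{equation}
Since $r_2\le r_\pm\le r_0$, it follows for all $r>r_+$ that
\begin{equation}\label{e.key}
\frac{\p_yf}{\sigma}=r-r_0+\frac12\sum_\pm\frac{r-r_2}{r-r_\pm}\,(r_0-r_\pm)\ \ge\ r-M\ \ge\ \sqrt\Delta .
\end{equation}
Thus $\p_rf\ge\sigma$. For $r\ge r_0$ we have $r-r_0\le\sqrt\Delta$, so $0\le f\le\sigma(r-r_2)$. This proves (2) in Case 1.

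In Case 2, the same computation applies to $p-p(r_+)$, whose larger zero is $r_+$. The remaining term $p(r_+)/\sqrt\Delta$ is explicit. For $r\ge r_0$ we obtain
\[
\p_yf\ge\sigma(r-M)\Big(1-\frac{\epsilon^3}{\Delta}\Big),\qquad 0<f\le\sigma(r+2r_++\epsilon^2).
\]
On this range $\epsilon^3/\Delta\le\epsilon\le\frac12$, and $\epsilon^3r/\Delta$ is bounded. So (2) follows again.

(3) We have $f(r_0)=0$ in Case 1. In Case 2 we have $f(r_0)\le C\epsilon\sigma$, since $(r_0-r_+)/\sqrt{\Delta(r_0)}=\epsilon/(r_0-r_-)\le\epsilon/2d$. By \eqref{e.fy}, $\p_yf\le p'\le C\sigma$ on $[r_0,r']$. This gives the first two claims for small $\ell$ and $\epsilon$. If $\kappa>0$, then $\p_yf\ge\sigma d/2$ by the proof of (2). If $\kappa=0$, then $r-M=\sqrt\Delta$, so $\p_yf=p'-f\ge r_+\sigma-f\ge r_+\sigma/2$.
\end{proof}

From now on $\epsilon\le d\ell/36$ is fixed. Let $r_b$ be the midpoint of the barrier, $y(r_b)=y(r_0)+\ell$.

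\subsection{Estimates for the radial equation}

\begin{proposition}\label{p.ode}
Let $(\sigma,k)\in\Theta^+$ with $p(r_+)\neq0$. Let $\lambda\ge r_+\sigma/6$, and suppose that $\lambda/3\le|\cA(\sigma)|\le2\lambda$ on $\fh_\sigma$. For a large constant $C_1$, set $\mu=\lambda(\sigma r+C_1\lambda)^{-2}\p_rf$. Then every $X\in H^1(\rr_x;\fh_\sigma)$ solving \eqref{e.ode} satisfies, with norms in $L^2(dx;\fh)$,
\begin{align}
\int_{r_1}^\infty\mu|X|^2dr&\le2|X(r_1)|^2+4\|\one_{\{r>r_1\}}X\|\,\|\one_{\{r>r_1\}}Y\|\quad\text{for }r_1\ge r_0,\label{e.M1}\\
\int_{r_0}^\infty\mu|X|^2dr&\le8\,\ee^{\lambda\ell/6}\|X\|\,\|Y\|.\label{e.M2}
\end{align}
Every solution of \eqref{e.ode} with $Y=0$ satisfies
\begin{equation}\label{e.M3}
|X(r_b)|^2\le C\lambda^2\ee^{-\lambda\ell/3}\int_{r_0}^{r'}\mu|X|^2dr .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Proof of \eqref{e.M1}.} On $[r_0,\infty)$ let $\cM=(f+B)/(\sigma r+C_1\lambda)$. Then
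\[
(\sigma r+C_1\lambda)^2\p_r\cM=\sigma(r\p_rf-f)-\sigma\cA+C_1\lambda(\p_rf+m\Gamma^0).
\]
By Lemma \ref{l.pot}(2) and $\sigma\le C\lambda$, the sum of the first two terms is at least $-C\lambda\p_rf$. The last term is at least $\frac12C_1\lambda\p_rf$, because $m\le\sigma/4\le\frac12\p_rf$. So for large $C_1$ we have $\p_r\cM\ge\mu$, and also $\|\cM\|\le2$. Integrating \eqref{e.mult} gives \eqref{e.M1}.

\emph{Proof of \eqref{e.M2}.} In Case 1 we have $f<0$ on $(r_+,r_0)$. We extend $\cM$ continuously to this interval by $\cM=(f+B)/(\sigma r+C_1\lambda-f)$. There $\|\cM\|\le2$, and
\begin{align*}
(\sigma r+C_1\lambda-f)^2\p_r\cM&=(\p_rf)(\sigma r+C_1\lambda+B)-f(\sigma+m\Gamma^0)+C_1\lambda m\Gamma^0-\sigma\cA\\
&\ge\sigma\lambda\big(C_1-2-\tfrac14C_1-2\big)\ge0
\end{align*}
if $C_1\ge6$. Integrating \eqref{e.mult} over the whole line gives \eqref{e.M2}.

In Case 2 we have $\|B\|\le3\lambda$ for $r\le r_0$. So \eqref{e.norm} gives $\p_x(\ee^{-6\lambda y}|X|^2)\le2\ee^{-6\lambda y}|X||Y|$. The horizon is now at finite $y$-distance, namely
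\[
y(r_0)-y(r_+)=\operatorname{arsinh}(\epsilon/d)\le\ell/36 .
\]
Hence $|X(r_0)|^2\le2\ee^{\lambda\ell/6}\|X\|\|Y\|$, and we apply \eqref{e.M1} with $r_1=r_0$.

\emph{Proof of \eqref{e.M3}.} On the barrier, $0\le f\le\lambda/6$ and $|B|\ge\lambda/3$. So $B^2+fB\ge\lambda^2/18$, and \eqref{e.convex} gives $\p_y^2|X|^2\ge\frac19\lambda^2|X|^2$. With $y_b=y(r_b)$, it follows that
\[
|X(y_b+s)|^2+|X(y_b-s)|^2\ge2\cosh(\lambda s/3)\,|X(y_b)|^2,\qquad0\le s\le\ell .
\]
By Lemma \ref{l.pot}(3), $\mu\,dr\ge c\lambda^{-1}dy$ on the barrier. Integrating in $s$ gives \eqref{e.M3}.
\end{proof}

\subsection{Proof of Theorem \ref{t.tunnel}}
\emph{Step 1: reduction to localized solutions.} Different values of $k$ are orthogonal for both norms in the theorem, so we may fix $k$. The set
\[
\mathcal O=\{\sigma:\ (\sigma,k)\in\Theta^+,\ p(r_+)\ne0\}
\]
is open, and $H$ has no eigenvectors in $\Ran P$. By Fatou's lemma, it suffices to estimate $\phi_0\in\Ran P$ with $L\phi_0=k\phi_0$ whose $H$-spectrum is a compact subset of $\mathcal O\cap[n,n+1]$.

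Fix an even $\chi_0\in\coinf((-\frac32,\frac32))$ equal to $1$ on $[-1,1]$, and $\zeta_0\in\coinf(\rr)$ equal to $1$ near $[0,1]$. By Subsect.~\ref{ss.loc} and Lemma \ref{l.pot}(1),
\[
\phi_0=\sum_\lambda\phi_\lambda,\qquad \phi_\lambda=\zeta_0(D_t-n)\big(\chi_0(\cA(D_t)/\lambda)-\chi_0(2\cA(D_t)/\lambda)\big)\phi_0 ,
\]
where the sum is over dyadic $\lambda\ge2r_+n/9$. Each $\phi_\lambda$ satisfies \eqref{e.noin}, and $\|\phi_\lambda\|\le C\|\phi_0\|$. Moreover $\phi_\lambda$ is localized by some $\Pi$ with $\supp\zeta\subset\mathcal O\cap(n-1,n+2)$ and $\supp\chi\subset\{\frac13\le|s|\le2\}$. For $\sigma\in\supp\zeta$, Proposition \ref{p.ode} then applies. It remains to show that $\phi=\phi_\lambda$ satisfies
\begin{equation}\label{e.goal}
\int_\rr\int_{r'}^{r''}|\Psi|^2\,dr\,dt\le C\lambda^3\ee^{-\lambda\ell/6}\|\phi\|^2 .
\end{equation}

\emph{Step 2: the solution is small in the barrier.} Apply \eqref{e.M2} to $X_T(\sigma)$ and integrate in $\sigma$. By Lemma \ref{l.time}(1),
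\[
\iint_{r>r_0}\mu|X_T|^2dr\,d\sigma\le C\ee^{\lambda\ell/6}\|\phi\|^2 .
\]
Since $\mu\ge c\lambda^{-1}$ on $[r',r'']$, Lemma \ref{l.time}(3) applies. So the Fourier transform $X$ of $\Psi$ solves the homogeneous radial equation and satisfies the same bound. Now \eqref{e.M3} gives
\begin{equation}\label{e.small}
\mathcal E:=\int|X(\sigma,r_b(\sigma))|^2d\sigma\le C\lambda^2\ee^{-\lambda\ell/6}\|\phi\|^2 .
\end{equation}

\emph{Step 3: the solution is small beyond the barrier at late times.} Since $\supp\zeta$ is a compact subset of $\mathcal O$, there is $x_1$ with $x_1\le x(r_b(\sigma))$ for all $\sigma\in\supp\zeta$. Choose $\vartheta$ in \eqref{e.cons} increasing from $0$ to $1$, and equal to $1$ for $x\ge x_1$. We integrate \eqref{e.cons} over all $t$, using \eqref{e.noin} and Plancherel's theorem. Since the flux is independent of $x$, we can evaluate it at $r_b(\sigma)$. This yields
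\[
\lim_{t\to+\infty}\int\vartheta\,\langle\Psi,\cJ\Psi\rangle\,dx=\int\langle X,\Gamma^1X\rangle\,d\sigma\le\mathcal E .
\]
Together with \eqref{e.noin}, we get $\limsup_{|t|\to\infty}\int_{x>x_1}|\Psi|^2dx\le2\mathcal E$.

\emph{Step 4: conclusion.} Apply \eqref{e.M1} to $X_T(\sigma)$ with $r_1=r_b(\sigma)$, integrate in $\sigma$ and let $T\to\infty$. By Lemma \ref{l.time}(3), the boundary term tends to $2\mathcal E$. By Lemma \ref{l.time}(2) and Step 3, the source term is at most $C\mathcal E$ in the limit. Hence
\[
\int\!\!\int_{r'}^{r''}\mu|X|^2dr\,d\sigma\le C\mathcal E .
\]
With \eqref{e.small} and $\mu\ge c\lambda^{-1}$, this proves \eqref{e.goal}. \qed

\section{The Unruh state and its Hadamard property}\label{s.unruh}

\subsection{The Unruh state}
Let $C_\infty^\pm=\one_{\rr^\pm}(H)(\one-P)$ on $\HI$. When $\kappa>0$ we extend it by zero to $\cH_{\rm I'}$.

\begin{definition}\label{d.unruh}
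If $\kappa=0$, the \emph{Unruh state} $\omega_{\MU}$ is the quasi-free state on $\MU=\MI$ with the covariances \eqref{e.CI}. If $\kappa>0$, the \emph{Unruh state} $\omega_{\MK}$ is the quasi-free state on $\MK$ with the covariances
\begin{equation}\label{e.CM}
C^\pm_{\MK}=S_L^*\one_{\rr^\pm}(-D_U)S_L+C^\pm_\infty+RC^\mp_\infty R^{-1},
\end{equation}
and $\omega_{\MU}$ is its restriction to $\MU$.
\end{definition}

The three terms in \eqref{e.CM} are projections acting in the three summands of
\[
\cH_{\MK}=\Ran S_L^*\oplus(\one-P)\HI\oplus R(\one-P)\HI .
\]
So $C_{\MK}^\pm$ are complementary projections, and $\omega_{\MK}$ is pure. Note that $RC^\pm_{\MK}R^{-1}=C_{\MK}^\mp$.

\subsection{Proof of Theorem \ref{t.main}(1) and (2)}
For $\kappa=0$, the operators \eqref{e.CI} are projections commuting with $H$ and $L$, and there is nothing to prove. Let $\kappa>0$. The operators $C^\pm_{\MK}$ commute with the flows of $v_{\sH}$ and $\p_\varphi$, hence also with that of $\p_t$. By \eqref{e.thermal}, their compressions to $\HI$ are \eqref{e.CI}.

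By causal convexity, the space of $L^2$ solutions on $\MU$ is the closure $\cH_{{\rm I}\cup{\rm II}}$ of $\GG\coinf(\MU)$ in $\cH_{\MK}$. We claim that
\begin{equation}\label{e.HU}
\cH_{{\rm I}\cup{\rm II}}=\Ran S_L^*\oplus(\one-P)\HI .
\end{equation}
A solution is orthogonal to the left-hand side if and only if it vanishes on $\{V>0\}$. It is orthogonal to the right-hand side if and only if it vanishes on $\MI$ and $S_L\phi=0$. The first condition implies the second by \eqref{e.jump}. Conversely, the second condition and \eqref{e.jump} show that $\one_{\{V>0\}}\phi$ is a solution on $\MK$ supported in $\{U\le0\le V\}$. It vanishes in the past of a Cauchy surface, so it is zero.

By \eqref{e.HU}, the projections $C^\pm_{\MK}$ preserve $\cH_{{\rm I}\cup{\rm II}}$. Hence $\omega_{\MU}$ is pure. \qed

\subsection{Hadamard property in $\MI$}

\begin{proposition}\label{p.ext}
For all $\kappa\ge0$ and $\phi\in\HI$ we have $\WF((C_{\rm I}^\pm)^{1/2}\phi)\subset\cN^\pm$.
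\end{proposition}

\begin{proof}
We prove the statement for $C^-_{\rm I}$. The other one is symmetric, using $\Theta^-$ and Lemma \ref{l.geo} for $-\xi$. Fix $(z,\xi)\in\cN^+$. We must show that both
\[
\phi_1=\chi^-(K)^{1/2}P\phi\qquad\text{and}\qquad\phi_2=\one_{\rr^-}(H)(\one-P)\phi
\]
are regular at $(z,\xi)$.

\emph{The term $\phi_2$.} If $\xi_t>0$, apply Lemma \ref{l.spec} with $v=\p_t$. If $\xi_t\le0$, the bicharacteristic crosses $\sH_-$ transversally by Lemma \ref{l.geo}. Since $S_-\phi_2=0$, Lemma \ref{l.trace} applies.

\emph{The term $\phi_1$.} If $p_\xi(r_+)>0$, apply Lemma \ref{l.spec} with $v=v_{\sH}$. Otherwise $p_\xi(r_+)\le0<p_\xi(r(z))$, which forces $\xi_t>0$. Choose $r_+<r_*<r'<r(z)<r''$ with $p_\xi(r_*)>0$, and let $\Theta^+$ be given by Theorem \ref{t.tunnel}. We split $\phi_1\in\Ran P$ according to the following partition of the joint spectrum of $(H,L)$.
\begin{enumerate}
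\item The part in $\{\sigma\le\sigma_0\}$ is regular at $(z,\xi)$, by Lemma \ref{l.spec} with $v=\p_t$.
\item The part in $\{\sigma>\sigma_0,\ p(r_*)\le0\}$ is regular at $(z,\xi)$, by Lemma \ref{l.spec} with $v=v_{r_*}$.
\item Consider the part in $\{\sigma>\sigma_0,\ p(r_*)>0,\ p(r_+)\ge\epsilon^3\sigma\}$. If $\kappa=0$ it vanishes, since $K$ has no kernel in $\Ran P$. If $\kappa>0$, then $\chi^-(K)^{1/2}\le\ee^{-c\sigma}$ on this set, and Lemma \ref{l.spec} with $v=\p_t$ applies.
\item The remaining part is $\phi_3=\one_{\Theta^+}(H,L)\phi_1$. By Theorem \ref{t.tunnel}, $D_t^N\phi_3\in L^2(\rr\times[r',r'']\times\bS^2)$ for all $N$. As $D_t$ is elliptic at $(z,\xi)$, $\phi_3$ is regular there.\qedhere
\end{enumerate}
\end{proof}

By Lemma \ref{l.crit}, this proves Theorem \ref{t.main}(3) when $\kappa=0$.

\subsection{Hadamard property in $\MK\setminus\sH_L$}
The next proposition completes the proof of Theorem \ref{t.main}. It also gives the `if' part of Theorem \ref{t.sharp}(1).

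\begin{proposition}\label{p.int}
If $\kappa>0$, then $\omega_{\MK}$ is Hadamard on $\MK\setminus\sH_L$.
\end{proposition}

\begin{proof}
Since $C^\pm_{\MK}$ are projections, we must show that $\WF(C^\pm_{\MK}\phi)\subset\cN^\pm$ over $\{V\ne0\}$. By the wedge reflection it is enough to consider $\{V>0\}$, and we again treat $C^-_{\MK}$. Take a bicharacteristic in $\cN^+$ that meets $\{V>0\}$. By Lemma \ref{l.gh} there are two cases.

Suppose that it meets $\MI$. Let $\pi_{\rm I}:\cH_{\MK}\to\HI$ be the restriction map and $T=\pi_{\rm I}C^-_{\MK}$. Then $TT^*=C_{\rm I}^-$, so $\Ran T=\Ran(C_{\rm I}^-)^{1/2}$ by the polar decomposition. Proposition \ref{p.ext} and propagation of singularities give the claim.

Suppose that it crosses $\sH_L$ transversally. At the crossing point $\xi\cdot(-\p_U)>0$. The wavefront set of
\[
S_LC^-_{\MK}\phi=\one_{\rr^-}(-D_U)S_L\phi
\]
is contained in $\{\xi\cdot(-\p_U)\le0\}$. So Lemma \ref{l.trace} applies.
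\end{proof}

\section{Invariant Hadamard states}\label{s.inv}

In this section $\kappa>0$.

\subsection{Rigidity on the horizons}
We first show that the Hadamard condition along one long horizon determines an invariant state on the other.

\begin{lemma}\label{l.rigid}
Let $C^\pm$ be bounded self-adjoint operators on $\cH_{\MK}$ that commute with the flow of $v_{\sH}$. Suppose that $\WF(C^\pm\phi)\subset\cN^\pm$ over an open set $\cU$, for all $\phi\in\cH_{\MK}$. Let $O\subset S(r_+)$ be the open set of points whose generator in $\sH_L$ meets $\cU$. Then
\[
C^\pm S_R^*\one_{\rr^\mp}(D_V)h=0
\]
for all $h\in L^2(\sH_R)$ that vanish outside $\rr_V\times O$. The same holds with $(\sH_L,\sH_R,S_R,D_V)$ replaced by $(\sH_R,\sH_L,S_L,-D_U)$.
\end{lemma}

\begin{proof}
We treat $C^+$, the other cases being symmetric. By density we may assume that
\[
h(V,\cdot)=\int\ee^{\ii V\eta}h_0(\eta,\cdot)\,d\eta,\qquad h_0\in\coinf((-\infty,0)\times O).
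\]
Put $h_s=s^{1/2}h(sV,\cdot)$. By invariance, $\|C^+S_R^*h_s\|$ does not depend on $s$. We show that it tends to $0$ as $s\to\infty$.

Over $S(r_+)$, the spinor bundle is $\Ker\gamma(dU)\oplus\Ker\gamma(dV)$. So near $S(r_+)$ we can choose a smooth bundle map $E$, from classes modulo $\Ker\gamma(dU)$ over $S(r_+)$ to spinors, which selects a representative on $S(r_+)$ and satisfies $\gamma(dV)E=0$ on $\sH_L$. Let $\chi\in\coinf(\rr)$ have small support and equal $1$ near $0$. Set $\psi_s=\chi(V)Eh_s$.

The trace of $\psi_s$ on $\sH_R$ is $h_s+o(1)$ in $L^2(\sH_R)$. Moreover, $\slashed D\psi_s$ is bounded in $L^2$ on each surface $\{U={\rm const}\}$, uniformly in $s\ge1$ and small $U$. Indeed, the only term with an extra factor $s$ is $\chi(V)\gamma(dV)E\,s^{3/2}(\p_Vh)(sV)$, and $\gamma(dV)E=O(V)$.

For $0<\varepsilon<1$, pair \eqref{e.jump} for $\sH_R$ with the test section $w=\chi(U/\varepsilon)\psi_s$. This gives $S_R^*(w|_{\sH_R})=c_0\GG(\one_{\{U>0\}}\slashed Dw)$ with $|c_0|=1$. Therefore
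\begin{equation}\label{e.scale}
S_R^*h_s=c_0\GG w_s+O(\varepsilon^{1/2})+o(1),\qquad w_s=\one_{\{U>0\}}\,\varepsilon^{-1}\chi'(U/\varepsilon)\gamma(dU)\psi_s ,
\end{equation}
where the $O(\varepsilon^{1/2})$ term is uniform in $s$.

Fix $\varepsilon$. The family $w_s$ is bounded in $L^2_{\rm c}$ and tends weakly to $0$. It is $O(s^{-\infty})$ away from $\sH_L$, and it oscillates with the phases $s\eta V$, $\eta<0$. So it concentrates microlocally on the rays of $-dV$ over a compact set of points of $\sH_L$ lying on generators through $O$. These covectors belong to $\cN^-$, and their bicharacteristics pass over $\cU$. By propagation of singularities, they have a conic neighborhood that avoids $\WF(C^+\phi)$ for all $\phi$.

Choose a compactly supported pseudo-differential operator $\sA$ of order $0$, microsupported in this neighborhood and microlocally equal to the identity near these covectors. Then $(\one-\sA^*)w_s\to0$ in $L^2$. By the closed graph theorem, $\sA C^+:\cH_{\MK}\to H^1$ is bounded, hence compact into $L^2$. So $C^+\GG\sA^*$ is compact, and $C^+\GG w_s\to0$. Now \eqref{e.scale} gives $\|C^+S_R^*h\|\le C\varepsilon^{1/2}$ for every $\varepsilon$.
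\end{proof}

\subsection{Two properties of the classical scattering}

\begin{lemma}\label{l.class}
Let $\phi\in\HI$.
\begin{enumerate}
\item If $S_-\phi=S_+\phi=0$, then $\phi=0$. In other words, $\Ran W_-+\Ran W_+$ is dense in $\HI$.
\item If $\phi\in\Ran W_-\cap\Ran W_+$ and $\phi=\one_{(m,\infty)}(H)\phi$, then $\phi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (2) we will only use that \eqref{e.noin} holds for both $t\to-\infty$ and $t\to+\infty$. By Subsect.~\ref{ss.loc}, we may then assume in both parts that $\phi$ is localized, with $\supp\zeta\subset(m,\infty)$ in part (2). In this proof the constants depend on the localization.

Since $b$ is integrable near $x=-\infty$, identity \eqref{e.norm} and Gronwall's lemma give $|X(x)|^2\le C\|X\|\|Y\|$ for $x\le0$ and all $H^1$ solutions of \eqref{e.ode}. By Lemma \ref{l.time}, the Fourier transform $X$ of $\Psi$ therefore lies in $L^2(d\sigma;H^1_{\rm loc})$ and solves the homogeneous radial equation.

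(1) As in \cite[Lemma 3.1]{FKSY}, the function $\tilde X=\exp(\ii\Gamma^1\int_0^xbf)X$ satisfies $|\p_x\tilde X|\le Cb|\tilde X|$ for $x\le0$. So it has a limit in $L^2(d\sigma;\fh)$ as $x\to-\infty$, and $X=0$ if this limit vanishes.

Since $bf=\sigma+\nu$, the $\fh_+$ component of $\tilde X(\cdot,x)$ is the Fourier transform of $F_+(\cdot,x)$. Thus $F_+(\cdot,x)$ converges in $L^2(\sH_-)$. Averaging \eqref{e.weak} over $t\in[-T-1,-T]$ for compactly supported $h$ shows that the limit is $S_-\phi$. In the same way, the $\fh_-$ component converges to the Fourier transform of $S_+\phi$. Both limits vanish, so $\phi=0$.

(2) Uniformly on $\supp\zeta$, we have $f=\sigma r+O(1)$ and $\p_rf=\sigma+O(r^{-2})$ as $r\to\infty$. Choose $r_1$ so large that $f+B\ge0$ and $\p_rf\ge m+c$ for $r\ge r_1$. Let $\cM=(f+B)/(r+r_2)$. For large $r_2$,
\[
(r+r_2)^2\p_r\cM=r\p_rf-f-\cA+r_2(\p_rf+m\Gamma^0)\ge1\quad\text{on }[r_1,\infty).
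\]
As $\cM$ is bounded and $\cM(r_1)\ge0$, identity \eqref{e.mult} gives
\[
\iint_{r>r_1}(r+r_2)^{-2}|X_T|^2dr\,d\sigma\le C\|\one_{\{r>r_1\}}X_T\|\,\|\one_{\{r>r_1\}}Y_T\| .
\]
The right-hand side tends to $0$ by Lemma \ref{l.time}(2). So $X$ vanishes for $r>r_1$, and hence everywhere by the radial equation.
\end{proof}

\subsection{Proof of Theorem \ref{t.sharp}}
(1) In view of Proposition \ref{p.int}, suppose that $\omega_{\MK}$ is Hadamard on an open set that meets $\sH_L$. By Lemma \ref{l.crit} and axisymmetry, Lemma \ref{l.rigid} applies to $C^\pm_{\MK}$ with a non-empty rotation-invariant set $O$. Since $C^+_{\MK}+C^-_{\MK}=\one$, it gives $C^+_{\MK}S_R^*h=S_R^*\one_{\rr^+}(D_V)h$ for $h$ supported in $\rr\times O$. Take $h\in L^2(\sH_+)$, restrict to $\MI$ and use \eqref{e.thermal}. We obtain
\[
C_{\rm I}^+\phi=\chi^+(K)\phi\quad\text{for }\phi=W_+h .
\]
The space of such $h$ is invariant under the flow of $\p_t$, whose generator has spectrum $\rr$ on it. So we can choose $h\neq0$ with $\phi=\one_{(m,\infty)}(H)\phi$. Then \eqref{e.CI} gives
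\[
0=(C^+_{\rm I}-\chi^+(K))\phi=\chi^-(K)(\one-P)\phi .
\]
Since $\chi^->0$, we get $\phi\in\Ran P=\Ran W_-$. This contradicts Lemma \ref{l.class}(2).

(2) Let $C^\pm$ be the covariances of a state with the stated properties. Extend them by zero from $\cH_{{\rm I}\cup{\rm II}}$ to $\cH_{\MK}$. Every generator of $\sH_R$ meets $\MU$, so the second form of Lemma \ref{l.rigid} applies with $O=S(r_+)$. By \eqref{e.HU}, $C^++C^-=\one$ on $\Ran S_L^*$. Hence
\begin{equation}\label{e.rigL}
C^\pm S_L^*=S_L^*\one_{\rr^\pm}(-D_U).
\end{equation}
Thus $C^\pm$ are block diagonal in the decomposition \eqref{e.HU}. Their second blocks are $C^\pm_\infty$ by hypothesis. So $C^\pm$ are the covariances of $\omega_{\MU}$. These are projections, so they determine the state.

(3) Let $C^\pm$ be the covariances of an invariant Hadamard state on $\MK$. Lemma \ref{l.rigid} gives \eqref{e.rigL} and also $C^\pm S_R^*=S_R^*\one_{\rr^\pm}(D_V)$. By \eqref{e.thermal}, the compression of $C^+$ to $\HI$ agrees with $\chi^+(K)$ on $\Ran W_-+\Ran W_+$. By Lemma \ref{l.class}(1), it agrees with $\chi^+(K)$ on all of $\HI$. Lemma \ref{l.crit} then gives $\WF(\chi^+(K)\phi)\subset\cN^+$ for all $\phi\in\HI$.

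If $a\neq0$, then $v_{\sH}$ is space-like at distant points of the equatorial plane. At such a point there is $\xi\in\cN^-$ with $\xi\cdot v_{\sH}>0$. By Lemma \ref{l.spec}, $\chi^-(K)\phi$ is regular at $\xi$. So every $\phi=\chi^+(K)\phi+\chi^-(K)\phi$ in $\HI$ is regular at $\xi$. This is impossible, because geometric optics provides $L^2$ solutions that are singular along any prescribed null bicharacteristic. \qed

\appendix

\section{Cauchy surfaces and null geodesics}\label{s.app}

\subsection{Time functions}
As in \cite[App.~C]{GHW}, we modify the tortoise coordinate. Define $\tilde x(r)$ by
\[
\Delta\,\frac{d\tilde x}{dr}=\big((r^2+a^2)^2-(a^2+M^2)\Delta\big)^{1/2}.
\]
The radicand is positive, and $\tilde x-x$ is smooth across $r=r_+$ for all $\kappa\ge0$. A direct computation gives
\begin{equation}\label{e.timef}
g^{-1}\big(d(t\pm\tilde x),d(t\pm\tilde x)\big)=-\rho^{-2}(M^2+a^2\cos^2\theta)<0 .
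\end{equation}

\begin{proof}[Proof of Lemma \ref{l.gh}]
By \eqref{e.timef}, $|d\tilde x|\le dt$ along future directed causal curves in $\MI$. Since $\tilde x$ maps $(r_+,\infty)$ onto $\rr$, the first claim follows.

If $\kappa>0$, use the coordinates $(\tilde U,\tilde V)=\ee^{\kappa(\tilde x-x)}(U,V)$. They range over $\rr^2$, or over a set $\{\tilde U\tilde V>-c\}$ in the Schwarzschild case. By \eqref{e.timef} and continuity, $\tilde U$ is non-increasing and $\tilde V$ is non-decreasing along future directed causal curves, and $\tilde V-\tilde U$ has time-like gradient. So $\{V>0\}$ is causally convex.

Follow an inextendible causal curve in the direction of $\{U=V\}$. If it never reached this surface, it would stay over a compact triangle in the $(\tilde U,\tilde V)$ plane. It would then be imprisoned in a compact set, which the time function $\tilde V-\tilde U$ excludes. So $\{U=V\}$ is a Cauchy surface.

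Finally, a null geodesic that meets $\{V>0\}$ but not $\MI$ reaches this Cauchy surface in $\{V\le0\}$. So it meets $\sH_L$. It does so transversally, because a null geodesic tangent to $\sH_L$ is a generator.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.smooth}]
Let $\tau=t-\hat x(r)$, where $d\hat x=\vartheta\,d\tilde x$ and $\vartheta(r)\in[0,1]$ is a smooth function equal to $1$ near $r_+$ and to $0$ for large $r$. Then $\tau$ is smooth on $\MI\cup\sH_-$ and has time-like gradient.

A smooth space-compact solution $\phi$ is supported in $\{t-\tilde x\le C\}\cup\{t+\tilde x\ge-C\}$. For large $s$, its restriction to $\{\tau=s\}$ is therefore compactly supported in $\MI$, and it has flux $\|\phi\|^2$. On $\{\tau\le s,\ r\ge r_+\}$, the Dirac equation is a symmetric hyperbolic system with smooth coefficients. For the evolution towards the past, the null hypersurface $\sH_-$ is an outflow boundary. So $\phi$ is smooth up to $\sH_-$, and its flux through each level set of $\tau$ is at most $\|\phi\|^2$.
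\end{proof}

\subsection{Null geodesics of non-positive energy}

\begin{proof}[Proof of Lemma \ref{l.geo}]
Along a null bicharacteristic, the quantities $\xi_t$, $\xi_\varphi$ and
\[
\mathcal K=\xi_\theta^2+\big(\xi_\varphi/\sin\theta+a\sin\theta\,\xi_t\big)^2
\]
are constant. For a suitable affine parameter, $\rho^4\dot r^2=p_\xi^2-\Delta\mathcal K$. We have $\mathcal K>0$, since otherwise $p_\xi=\rho^2\xi_t\le0$.

Because $\xi_t\le0$, the function $p_\xi$ is non-increasing. So on the interval where $p_\xi>0$, the function $p_\xi/\sqrt\Delta$ has negative derivative and decreases from $+\infty$ to $0$. The allowed region is therefore an interval $(r_+,r_1]$, and $r_1$ is a simple turning point. Followed to the past, the geodesic reaches $r=r_+$ at a finite parameter, with $\rho^2\dot r\to p_\xi(r_+)>0$.

On this last branch, the radial component of $\xi$ in the coordinates adapted to $\sH_-$ equals $\mathcal K/\big(p_\xi+(p_\xi^2-\Delta\mathcal K)^{1/2}\big)$, which is bounded. So the bicharacteristic extends across $\sH_-$ and crosses it transversally.
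\end{proof}

\end{document}
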